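# Nielsen uniqueness and isomorphism rigidity for random groups at densities below 1/2

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $m\ge2$ and $0<d<1/2$. Put $F=F(a_1,\dots,a_m)$, $q=2m-1$ and $N=\lfloor q^{d\ell}\rfloor$. Let $R=(r_1,\dots,r_N)$ consist of independent uniform cyclically reduced words of length $\ell$, and let
$$\pi:F\to G=\langle a_1,\dots,a_m\mid R\rangle$$
be the quotient map. This is Gromov's density model. The image $G^+$ of the words of even length has index at most 2. We write *w.o.p.* for "with probability at least $1-e^{-c\ell}$ for large $\ell$", where $c>0$.

### Previous results

Kapovich and Schupp [KS1] proved *Nielsen uniqueness* for generic presentations with a fixed number of relators: every $m$-tuple generating a non-free subgroup is Nielsen equivalent to $(a_1,\dots,a_m)$. They deduced a solution of the isomorphism problem for generic one-relator groups. The strongest later results I know are these.

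- Generic presentations with a fixed number of relators define isomorphic groups only if they agree up to the obvious symmetries, and these groups have trivial outer automorphism group. This is due to Kapovich–Schupp–Shpilrain [KSS] for one relator, and to Kapovich [K] (2026) in general.
- Nielsen uniqueness holds at sufficiently small positive density [KS2]. So does Arzhantseva's theorem that subgroups of bounded rank and infinite index are free and quasiconvex. These proofs use small cancellation.
- Tsai [T1] showed that all $(m-1)$-generated subgroups are free if $d<1/(120m^2\ln 2m)$. In [T2] he showed that $a_1,\dots,a_k$ generate $G$ if $2k-1>q^{1-d}$. When $2k-1<q^{1-d}$, he proved freeness for subgroups carried by rank $k$ graphs whose size is at most a small multiple of $\ell$.
- For $d<1/2$, solutions in $G$ of a *fixed* system of equations lift to $F$ (Massalha [M]).

### New results

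For a finitely generated $J\le F$ put $\omega(J)=\limsup_n|\{g\in J:|g|\le n\}|^{1/n}$. Call $J$ *heavy* if $\omega(J)\ge q^{1-d}$, and *light* otherwise.

**Theorem 1.** Fix $k$. For every $0<d<1/2$, the following hold w.o.p.

(a) $\pi(J)\supseteq G^+$ for every heavy $J$ of rank at most $k$.

(b) Every $k$-tuple in $G$ lifts to a tuple in $F$ generating a subgroup $J$ such that either $J$ is heavy, or $\pi$ embeds $J$ as a quasiconvex subgroup.

In particular, every $k$-generated subgroup of $G$ is free and quasiconvex or has index at most 2.

Let $\omega_m$ be the largest real root of $x^3-(2m-3)x^2-x-(2m-1)$, and put $d_m=1-\log_q\omega_m$. Thus $d_2\approx0.312$, $d_3\approx0.196$, and $d_m\sim1/(m\ln2m)$.

**Theorem 2.** The following hold w.o.p.

(a) $G$ has rank exactly $\lceil(q^{1-d}+1)/2\rceil$. Every subgroup of smaller rank is free.

(b) Every generating $k$-tuple is Nielsen equivalent to a tuple of words of length at most $C(m,d,k)$. So the number of Nielsen classes is bounded independently of $\ell$.

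(c) If $d<d_m$, every $m$-tuple generating a non-free subgroup is Nielsen equivalent to $(a_1,\dots,a_m)$.

(d) The bound $d_m$ is sharp. There is $d_m'>d_m$ such that, for $d_m\le d<d_m'$, the tuple $(a_1,\dots,a_{m-1},a_m^2)$ generates $G$ and is not Nielsen equivalent to $(a_1,\dots,a_m)$.

Isomorphism rigidity survives the failure of Nielsen uniqueness. A *relabelling* is an automorphism of $F$ permuting the letters $a_i^{\pm1}$.

**Theorem 3.** For every $0<d<1/2$ there are sets $\mathcal P_\ell$ of relator tuples, with $R\in\mathcal P_\ell$ w.o.p., such that the following hold for all $R,R'\in\mathcal P_\ell$ and their groups $G,G'$.

(a) Every injective homomorphism $G'\to G$ is an isomorphism and is, up to conjugation, induced by a relabelling.

(b) $\operatorname{Out}(G)=1$.

(c) Whether $G\cong G'$ is decidable in time polynomial in the size of the presentations. If $d<1/4$, then $G\cong G'$ exactly when $R$ and $R'$ agree, after a relabelling, as sets of cyclic words up to inversion.

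For different large $\ell$, the Euler characteristic distinguishes the groups. Theorem 3 compares two generic presentations; it does not treat a generic presentation against an arbitrary one.

The proofs of Theorems 1(b) and 2(c) use only $N\le q^{d\ell}$, so they also cover a fixed number of relators of length $\ell$. The main new tool is Proposition 10, which replaces small cancellation by minimizing van Kampen area over all lifts of a tuple.

## 2. Preliminaries

We may assume $k\ge m$. Constants depend only on $m,d,k$, and $\ell$ is large. *Polynomial* means bounded by a fixed power of $\ell$. The exponent in a conclusion may depend on the exponents in the hypotheses.

We use the following known results.

**(R)** (Gromov, Ollivier [O1, O2].) For each $\varepsilon>0$, w.o.p. every reduced diagram with $K$ faces has boundary length at least $(1-2d-\varepsilon)\ell K$, the Cayley graph $X$ of $G$ is $\delta$-hyperbolic with $\delta=C\ell$, and the presentation is aspherical.

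Hence $\chi(G)=1-m+N$, $\dim H_2(G;\mathbb Q)\ge N-m$, and $G$ is not virtually free.

The next three facts about $X$ are standard [CDP]. Here $(x|y)_z$ is the Gromov product.

**(H1)** Let $\kappa$ be at least a large constant multiple of $\delta$. If $\operatorname{dist}(x_i,x_{i+1})\ge10\kappa$ and $(x_{i-1}|x_{i+1})_{x_i}\le\kappa$ for all $i$, then $\operatorname{dist}(x_0,x_n)\ge6\kappa n$ and $(x_1|x_n)_{x_0}\ge8\kappa$.

**(H2)** Call a sequence with steps at most $M$ an *$M$-quasigeodesic* if $|i-j|\le M(\operatorname{dist}(x_i,x_j)+1)$ for all $i,j$. For polynomial $M$ there is a polynomial $L$ such that a sequence satisfying these conditions for $|i-j|\le L$ is an $L$-quasigeodesic. It is within Hausdorff distance $L$ of any geodesic with the same endpoints. The polynomial dependence follows from (H1) and the quantitative Morse lemma [GS].

**(H3)** Let $x,x'$ be nearest points to $y,y'$ in a $Q$-quasiconvex set. If $\operatorname{dist}(x,x')$ is at least a large constant multiple of $Q+\delta$, then $\operatorname{dist}(y,y')\ge\operatorname{dist}(y,x)$.

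**(S)** (Kaimanovich–Kapovich–Schupp [KKS].) For an endomorphism $\psi$ of $F$ and a uniform reduced word $v$ of length $n$, the ratio $|\psi(v)|/n$ converges in probability to a constant $\lambda(\psi)$. For an automorphism, $\lambda(\psi)>1$ unless $\psi$ is a relabelling followed by a conjugation.

### Growth of graphs

The *nodes* of a based Stallings graph are its base vertex and its vertices of degree at least 3. They cut it into *arcs*. In rank at most $k$ there are at most $2k$ nodes and $3k$ arcs. The growth of a finite connected graph is the exponential growth rate of its reduced paths. For the Stallings graph of $J$ it equals $\omega(J)$.

Collapsing a non-loop edge cannot decrease growth. So a subgroup of rank $j\ge1$ has growth at most $2j-1$.

**Lemma 4.** Consider subgroups of $F$ of rank at most $k$.

(a) There are $\theta_0<1-d$ and $C$ such that, in the Stallings graph of any light subgroup, at most $Cq^{\theta_0n}$ reduced paths of length $n$ start at a given node.

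(b) There is a finite list of heavy subgroups such that every heavy subgroup has a free factor conjugate to a member of the list.

(c) A connected graph of rank at most $m$ and minimum degree at least 2, other than the $m$-edge rose, has growth at most $\omega_m$. Thus $\omega(J)\le\omega_m$ for every proper $J<F$ of rank at most $m$. Equality holds for $\langle a_1,\dots,a_{m-1},a_m^2\rangle$.

*Proof.* (a) There are finitely many topological types. For each type, Dickson's lemma shows that the arc-length vectors of light graphs have finitely many coordinatewise minimal elements. So every light graph subdivides one of finitely many light graphs. A reduced path of length $n$ from a node of a subdivision is determined by the at most $n$ original edges it enters.

(b) It suffices to find a heavy connected subgraph of bounded size. Suppose instead that $\Gamma_n$ is heavy and has no such subgraph with at most $n$ edges. Pass to a subsequence of fixed type in which each arc length is constant or tends to infinity. The nodes and the constant arcs form a graph with light components. Choose $w\in(1,q^{1-d})$ exceeding their growth rates. Then $Z=\sum_pw^{-|p|}$, summed over reduced paths in these components, is finite.

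If the remaining arcs have length at least $L$, the same sum over reduced based loops in $\Gamma_n$ is at most $\sum_iZ^{i+1}(6kw^{-L})^i$. This is finite for large $L$, contradicting heaviness.

(c) Graphs of rank less than $m$ have growth at most $2m-3$. Otherwise, collapse to a graph with two vertices, carrying $a\ge b$ loops and joined by $c$ edges, where $a+b+c=m+1$. If both degrees are at most $2m-2$, the growth is again at most $2m-3$. The remaining triples $(a,b,c)$ are $(m-1,0,2)$, $(m-2,0,3)$ and $(m-1,1,1)$.

By the Ihara–Bass formula, the growth is the largest root of
$$(x^2-2ax+2a+c-1)(x^2-2bx+2b+c-1)=c^2x^2.$$
For $x>1$ this reads $x-(2m-3)=f_i(x)$, where respectively
$$f_1=\frac{2(x+1)}{x^2+1},\qquad f_2=\frac{6(x+1)}{x^2+2}-2,\qquad f_3=\frac2{(x-1)^2+1}.$$
The function $f_1$ decreases on $[1,\infty)$, and the first equation has the solution $\omega_m\in(2m-3,q)$. For $x\ge3$ we have $f_2,f_3\le f_1$, which settles $m\ge3$. For $m=2$ the last two graphs have growth $2<\omega_2$. ∎

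Since $\sqrt q<\omega_m<q$, we have $0<d_m<1/2$.

**Lemma 5.** Let $e,e'$ be letters. Let $U$ be the set of reduced words of length $s$ that neither begin with $e$ nor end with $e'$. Every reduced word of even length at most $2s-8$ is a product of three elements of $UU^{-1}$.

*Proof.* Choose a letter $b\ne e^{\pm1}$. An even reduced word of length at most $2s-4$ that begins and ends in $\{b,b^{-1}\}$ has the form $h_1h_2^{-1}$ with $|h_1|=|h_2|\le s-2$. A common suffix extends both $h_i$ to elements of $U$. For a general $h$, apply this to $b^{\pm2}$ and to $b^{\pm2}hb^{\pm2}$, with signs chosen to avoid cancellation. ∎

**Proof of Theorem 1(a).** The argument extends one in [T2]. By Lemma 4(b) and normality of $G^+$, it suffices to treat one fixed heavy $J$ whose Stallings graph has minimum degree at least 2. Its non-backtracking matrix is irreducible.

Fix an edge leaving the base vertex, with label $a$, and write $\omega=\omega(J)$. By Perron–Frobenius, there is a period $p$ such that, for large multiples $n$ of $p$, at least $c\,\omega^n$ reduced paths of length $n+1$ begin and end with this edge. Their labels $v$ lie in $Ja$.

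Fix a reduced word $z$ beginning and ending with $a$. If $\omega<q$, choose it unreadable in the graph. Choose $s\in[8,8+p)$ so that $p$ divides $n=\ell-1-s-|z|$. Let $g$ be a reduced word of length $s$ that neither begins nor ends with $a^{-1}$.

The words $vgz$ are cyclically reduced, and together they have at least $c'\ell q^{(1-d)\ell}$ distinct cyclic permutations. This is clear if $\omega=q$. If $\omega<q$, the block $gz$ must meet every occurrence of $z$, so a cyclic word has only boundedly many such decompositions.

Hence w.o.p., for each $g$, one of these permutations is a relator, and $\pi(agz)\in\pi(J)$. So $\pi(J)$ contains all $\pi(agg'^{-1}a^{-1})$. By Lemma 5 it contains $G^+$. ∎

## 3. Counting subwords

For $S\subseteq\{1,\dots,N\}$ let $G_S=F/\langle\!\langle r_i:i\in S\rangle\!\rangle$, with area function $\operatorname{Area}_S$. Call $S$ *small* if $|S|\le\exp(\ell^{1/4})$. By (R), polynomially many relations of $G$ of polynomial length all hold in some $G_S$ with $|S|$ polynomial.

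A word $v$ traces an integral 1-chain $[v]$ from $1$ in the Cayley graph of $G_S$, or of $G$. We have $[vv']=[v]+v[v']$, and so
$$\|[v]\|_1\le|\gamma|+\ell\operatorname{Area}_S(v\gamma^{-1}).\tag{1}$$

Let $t$ be an odd integer with $|t-\sqrt\ell|\le1$. A *window* in a word is an occurrence of a subword $\beta$ of length $t$. Its *class* is $\{\beta,\beta^{-1}\}$. Relators are regarded as linear words.

For $0<\theta\le1$, a *$\theta$-dictionary* is an inversion-closed set $\mathcal D$ of at most $q^{\theta t}$ reduced words of length $t$. Classes in $\mathcal D$ have weight $\theta$, and all other classes have weight 1. Let $\nu(S)$ be the total weight of the distinct classes occurring in the relators indexed by $S$. Given $\varepsilon>0$, put
$$\operatorname{ex}(S)=\nu(S)-(1-d-\varepsilon)\ell|S|.$$

**Lemma 6.** Fix $\theta,\varepsilon$ and $x\ge0$, and a family of $q^{o(\ell)}$ dictionaries chosen independently of $R$. W.o.p. fewer than $q^{x\ell}$ nonempty small sets $S$ have $\operatorname{ex}(S)\le x\ell$ for some dictionary in the family. In particular, w.o.p. $\operatorname{ex}(S)\ge0$ for all small $S$ and all these dictionaries.

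*Proof.* Let $|S|=n$, and read its relators in order. Charge the first window of each class its weight, and charge all other windows zero. For some residue modulo $t$, the windows starting at that residue have total charge at most $\nu(S)/t$. They are disjoint and cover all but at most $2t$ letters of each relator.

Encode the relators by recording the dictionary, the residue, the uncovered letters, and for each chosen window one of the following:

- its word, if its class is new and outside $\mathcal D$;
- its index in $\mathcal D$, if its class is new and in $\mathcal D$;
- the position and orientation of an earlier window of the same class.

This determines the relators letter by letter. Indeed, overlapping windows cannot be mutually inverse, since their overlap would be a nonempty reduced word equal to its inverse.

There are at most $n\ell/t$ chosen windows, and each pointer has at most $2\ell\exp(\ell^{1/4})$ values. So at most $q^{x\ell+(1-d-\varepsilon)\ell n+o(\ell)n}$ tuples of words have $\operatorname{ex}\le x\ell$. Each has probability at most $q^{-\ell n}$, and there are at most $N^n$ sets $S$. The expected number of sets in question is therefore at most $q^{x\ell}\sum_{n\ge1}q^{-\varepsilon\ell n/2}$. Apply Markov's inequality. ∎

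Consider $K$ faces whose relator indices lie in a small set, with index $i$ used $\mu_i$ times. The *type* of a face window is its relator index together with its position. For each class that occurs, choose a type of that class with maximal $\mu_i$, and call it *preferred*. Let $W$ be the total weight of all face windows of preferred type. Counting by multiplicities, as in [O1], gives
$$W-(1-d-\varepsilon)\ell K=\sum_{h\ge1}\operatorname{ex}(\{i:\mu_i\ge h\})\ge0.\tag{2}$$

Now suppose these are the faces of a finite family of reduced van Kampen diagrams. Assume each diagram has a face and is bounded by a product of at most two reduced words.

Call a vertex a *corner* if it has degree other than 2, is the starting point of a face label, or is an endpoint of one of these boundary words. Corners cut the 1-skeleta into *segments*. Each diagram has at most two vertices of degree one, so Euler's formula gives $O(K)$ segments.

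A window on a face or on a diagram boundary is *regular* if it lies within a segment. There are $O(tK)$ irregular windows. A regular face window is *exterior* if its other side is the outside of the diagram. The other regular face windows are matched in pairs of the same class. Since the diagrams are reduced, the two members of a pair have different types, so at most one is preferred.

Give a face window *sign* $0$ if its word is in $\mathcal D$. Otherwise give it sign $+1$ if it is preferred, and $-1$ if not.

**Lemma 7.** Let $1/2\le\theta<1-d$ and $\eta=1-d-\theta$. For a family of dictionaries as in Lemma 6, w.o.p. the signs of the exterior windows in every such family of diagrams sum to at least $\eta\ell K$.

*Proof.* Take $\varepsilon=\eta/4$, and let $M_+,M_-,M_0$ count all face windows by sign. Their sum is at most $\ell K$, and (2) gives $M_++\theta M_0\ge(1-d-\varepsilon)\ell K$. Hence
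$$M_+-M_-=2(M_++\theta M_0)-(M_++M_-+2\theta M_0)\ge\tfrac32\eta\ell K.$$
Matched pairs contribute at most zero, and irregular windows contribute $O(tK)$. ∎

Call a fixed set $\mathcal L$ of reduced words *thin* if it is closed under subwords and inversion and has growth rate less than $q^{1-d}$.

**Lemma 8.** Let $\mathcal L$ be thin. The following hold w.o.p., with constants depending on $\mathcal L$.

(a) A reduced word of polynomial length that is trivial in $G$ and has $f$ windows outside $\mathcal L$ has area $O(f/\ell)$.

(b) Words in $\mathcal L$ label quasigeodesics with a common polynomial constant.

*Proof.* Part (a) is Lemma 7 for the dictionary of words of length $t$ in $\mathcal L$.

For (b), let $u\in\mathcal L$ have polynomial length. By (a), no nonempty subword of $u$ is trivial in $G$, so $\|[u]\|_1=|u|$ in $X$. Let $\gamma$ be a geodesic word for $\pi(u)$. The reduced form of $u\gamma^{-1}$ has at most $|\gamma|$ windows outside $\mathcal L$. By (a) and (1), $|u|=O(|\gamma|)$. Apply (H2). ∎

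We also need an elementary fact about powers.

**Lemma 9.** Let $z\ne1$ be cyclically reduced. If $z^n$ is a product in $F$ of $K$ conjugates of words of total length at most $L$, then $(n-6K)|z|\le L$.

*Proof.* We may take these words cyclically reduced. Van Kampen's construction gives a diagram for $z^n$ with at most $K$ faces, of total perimeter at most $L$. It has no vertex of degree one, and so at most $3K$ maximal arcs. An arc bordering no face is shorter than $z$, since otherwise $z$ would be conjugate to $z^{-1}$. Thus $n|z|\le L+6K|z|$. ∎

## 4. Lifting relations

Let $F_j$ be free on $x_1,\dots,x_j$, with $j\le k$. A *lift* of $\rho:F_j\to G$ is a homomorphism $\psi:F_j\to F$ with $\pi\psi=\rho$. It is *light* if its image is light.

**Proposition 10.** There is a constant $C_0$ such that the following holds w.o.p. Suppose all lifts of $\rho:F_j\to G$ are light. Let $\psi_0$ be a lift, let $S$ be small, and suppose that $\psi_0(w_i)=\gamma_i$ in $G_S$ for a finite family of pairs $(w_i,\gamma_i)\in F_j\times F$. Then some lift $\psi$, agreeing with $\psi_0$ in $G_S$, satisfies
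$$\sum_i\operatorname{Area}_S(\psi(w_i)\gamma_i^{-1})\le\frac{C_0}{\ell}\sum_i|\gamma_i|.$$

No bound is imposed on $\psi_0$, on the $w_i$, or on the number of pairs. Pairs may be repeated.

*Proof.* For the Stallings graph $\Gamma$ of a light subgroup of rank at most $k$, let $\mathcal D(\Gamma)$ consist of the labels of the reduced paths of length $t$ that contain a node. Fix $\theta$ with $\max(\theta_0,1/2)<\theta<1-d$. By Lemma 4(a),
$$|\mathcal D(\Gamma)|\le2k(t+1)C^2q^{\theta_0t}\le q^{\theta t}.$$
This dictionary is determined by the topological type of $\Gamma$, the labels of arcs of length at most $2t$, and the first and last $t$ letters of the other arcs. So there are only $q^{O(t)}$ such dictionaries, and Lemma 7 applies to all of them.

Among lifts agreeing with $\psi_0$ in $G_S$, choose $\psi$ minimizing the total area $K$. Assume $K>0$ and put $L=\sum|\gamma_i|$. Let $\Gamma$ be the Stallings graph of $\psi(F_j)$, and let $u_i$ be the reduced word $\psi(w_i)$. Take minimal diagrams $D_i$ over $S$ for the words $u_i\gamma_i^{-1}$. Apply Section 3, with dictionary $\mathcal D(\Gamma)$, to those $D_i$ that have faces.

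Fix a class outside $\mathcal D(\Gamma)$ that occurs on a face. Let $\beta$ be the word of its preferred type, and let $a$ be the central letter. Write the corresponding relator, read from that letter, as $az^{-1}$. Thus $a=z$ in $G_S$.

Every path labelled $\beta$ in $\Gamma$ lies inside an arc. So a reduced based loop that crosses its central edge crosses the whole path. Replace the label $a$ by $z$ on all these central edges. Since $\beta\ne\beta^{-1}$, this is unambiguous. We obtain a lift $\psi'$ agreeing with $\psi$ in $G_S$. A word for $\psi'(w_i)$ results from replacing the central letter of every occurrence of $\beta^{\pm1}$ in $u_i$ by $z^{\pm1}$.

Modify $D_i$ at each such occurrence, as follows.

1. If the occurrence is regular and borders a preferred face window, remove that face and the central edge.
2. If it is regular and its other side also lies on $u_i$, replace the central edge by a path reading $z$. This treats both sides at once and adds no face.
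3. In all other cases, including when $D_i$ has no faces, attach a new face along the central edge on the outside.

Each face has at most one window of the preferred type of $\beta$. The operations of the first kind are therefore elementary collapses of distinct faces, and all the operations are compatible. They produce diagrams for the words $\psi'(w_i)\gamma_i^{-1}$. By minimality, there are at most as many occurrences of kind 1 as of kind 3.

Sum this inequality over all the classes. Occurrences of kind 1 are exactly the exterior windows of sign $+1$ along the $u_i$. An occurrence of kind 3 is an exterior window of sign $-1$, or lies opposite $\gamma_i$, or is irregular in a diagram with faces. The second alternative includes diagrams without faces, where $u_i=\gamma_i$, and accounts for at most $L$ occurrences. The third accounts for $O(tK)$.

So the signs of the exterior windows along the $u_i$ sum to at most $L+O(tK)$. Those along the $\gamma_i$ sum to at most $L$. Lemma 7 gives $\eta\ell K\le2L+O(tK)$, whence $K\le4L/(\eta\ell)$. ∎

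**Corollary 11.** For polynomial $L\ge1$ there is $n=O(L)$ such that every $g\ne1$ in $G$ has $|g|>L$ or $|g^n|>L$.

*Proof.* Suppose both lengths are at most $L$, with $n$ polynomial. The relation between geodesic words for $g$ and $g^n$ holds in $G_S$ for a small $S$. Cyclic subgroups of $F$ are light. By Proposition 10, $g$ has a lift $z\ne1$ such that $z^n$ is a product of at most $1+C_0L/\ell$ conjugates of words of total length at most $(1+C_0)L$. Lemma 9 gives $n=O(L)$. Choose $n$ just above this bound. ∎

## 5. Proof of Theorem 1(b)

Call $\rho:F_j\to G$ *tame* if all its lifts are injective and light. Tameness passes to conjugates. It also passes to restrictions to free factors, since their lifts extend.

Suppose no lift of a given $k$-tuple generates a heavy subgroup. Choose a lift generating a subgroup $J$ of least rank. Every lift of $\pi|_J$ gives another lift of the tuple. It is therefore light, and it is injective by minimality of the rank and the Hopf property. Thus $\pi|_J$ is tame. It remains to show that tame homomorphisms are injective with quasiconvex image. We may assume $j\ge1$.

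**Proposition 12.** Suppose $\rho$ is tame and has a lift $\psi$ with $P=\sum|\psi(x_i)|$ polynomial. Then $\rho$ is injective, and its image is quasiconvex with a polynomial constant.

*Proof.* For small $S$, let $\psi_S:F_j\to G_S$ be the induced map. It is injective: if $\psi_S(w)=1$, then Proposition 10 for the pair $(w,1)$ gives a lift that kills $w$.

We claim that there is a constant $C$ such that, whenever $\psi(w)=\gamma$ in $G_S$ with $S$ small:

(i) this equality holds in some $G_{S'}$ with $|S'|\le C(|\gamma|+P)$;

(ii) $w$ is a product of at most $C(|\gamma|+P)$ elements whose $\psi_S$-images have length at most $CP$.

Apply Proposition 10 to $(w,\gamma)$ together with $\lfloor|\gamma|/P\rfloor+1$ copies of each pair $(x_i,\psi(x_i))$. We get a lift $\psi'$ with
$$\sum_i\operatorname{Area}_S(\psi'(x_i)\psi(x_i)^{-1})\le\frac{2C_0P}{\ell},\qquad \operatorname{Area}_S(\psi'(w)\gamma^{-1})\le\frac{2C_0(|\gamma|+P)}{\ell}.$$
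The relators used in these diagrams give (i).

For (ii), let $X_S$ be the Cayley graph of $G_S$ and put $H=\psi_S(F_j)$. Let $E$ be the union of the supports of the chains $[\psi'(x_i)]$. By (1), $E$ has $O(P)$ edges and $\|[\psi'(w)]\|_1=O(|\gamma|+P)$. The support of $[\psi'(w)]$ lies in $HE$. It contains a path from $1$ to $\psi_S(w)$ of length $O(|\gamma|+P)$.

The image of this path in $H\backslash X_S$ is connected and has at most $|E|$ edges. So every vertex of the path is within $|E|$ of $H$. Choosing nearby points of $H$ along the path, and using injectivity of $\psi_S$, gives (ii).

Now let $T$ be the set of $w\in F_j$ such that $|\psi_S(w)|\le CP$ for some small $S$. It generates $F_j$. Take a shortest expression $w=t_1\cdots t_n$ over $T$. Let $w'$ be a subproduct with a polynomial number $n'$ of factors, and let $\gamma$ be a geodesic word for $\rho(w')$. By (i) for each factor, and by (R), the equality $\psi(w')=\gamma$ holds in some $G_S$ with $|S|$ polynomial. Then (ii) gives $n'\le C(|\gamma|+P)$.

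By (H2), the points $\rho(t_1\cdots t_i)$ form a quasigeodesic with a polynomial constant. This proves quasiconvexity. If $\rho(w)=1$, then $n$ is polynomial. Hence $\psi_S(w)=1$ for a small $S$, and $w=1$. ∎

To remove the bound on $P$ we minimize a graph, as in [AO], and separate short generators from long ones, as in [KW].

**Proposition 13.** Every tame $\rho$ is injective and has quasiconvex image.

*Proof.* Consider connected labelled graphs $\Gamma$, with an identification $F_j\cong\pi_1\Gamma$, whose labels induce a conjugate of $\rho$. Choose one with the fewest edges, and replace $\rho$ by that conjugate. It has no vertex of degree one and at most $3k$ arcs. Its arc labels are geodesic words in $G$; here no loop arc can have trivial label, by tameness. Let $f:\widetilde\Gamma\to X$ be the equivariant map.

Minimality has the following consequence.

*Sliding.* Let $y$ lie inside an arc of $\widetilde\Gamma$, at distance $s$ from its endpoint $x$. If $x'$ is joined to $x$ by a path whose projection avoids that of $(x,y]$, then $\operatorname{dist}(fx',fy)\ge s$.

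Otherwise we could replace the projection of $[x,y]$ by a shorter path from the projection of $x'$, labelled by a geodesic word, without changing $\rho$.

We show that for each $c$ there is $c'>c$ such that the proposition holds if no arc has length in $(\ell^c,\ell^{c'}]$. Iterating $c\mapsto c'$ gives $3k+1$ disjoint intervals, one of which contains no arc length, so this suffices.

Call an arc *short* if its length is at most $\ell^c$, and *long* otherwise. Let $B$ be a component of the union of the nodes and short arcs of $\widetilde\Gamma$. Its stabilizer is a free factor of $F_j$. By Proposition 12, the stabilizer injects in $G$, and $f(B)$ is $Q$-quasiconvex. Here $Q$ is polynomial with exponent depending only on $c$.

Let $y,y'$ lie on different long arcs leaving $B$ at $x,x'$, at distances $s,s'$ from $B$ that are less than half the respective arc lengths. By sliding, $\operatorname{dist}(fy,fB)=s$ and $\operatorname{dist}(fy',fB)=s'$. Put $D=\operatorname{dist}(fy,fy')$. We claim that
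$$s,s'=O((Q+\delta)D).\tag{3}$$

If the two half-arcs have different projections in $\Gamma$, sliding gives $s,s'\le D$. Otherwise a nontrivial element of the stabilizer of $B$ carries the first to the second. Let $g\ne1$ be its image in $G$. Since $|s-s'|\le D$, the element $g$ moves $fy$ by at most $2D$. By Corollary 11, applied to a conjugate of $g$, some power $g^n$ with $n=O(Q+\delta)$ moves $fx$ far enough for (H3) to apply. Thus
$$s\le\operatorname{dist}(fy,g^nfy)\le2nD.$$
By symmetry, (3) follows.

Take a reduced path between nodes of $\widetilde\Gamma$. Straighten its image by replacing each maximal passage through a component $B$ with a geodesic. A subpath of length less than $\ell^{c'}/2$ meets at most one of these geodesics. Let $D$ be the distance between its endpoints.

If it runs along long arcs on both sides of that geodesic, (3) and the triangle inequality bound its length by $O((Q+\delta)D)$. If it runs for length $s$ along a long arc on just one side, then $s\le D+Q$, so its length is at most $3D+2Q$. Otherwise it is geodesic.

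These bounds do not depend on $c'$. By (H2), for large enough $c'$ all straightened paths are uniform quasigeodesics. They stay within bounded distance of $\rho(F_j)$, which is therefore quasiconvex.

Finally, let $w\ne1$. Either $w$ stabilizes some $B$, or the number of long arcs between $x$ and $w^nx$ tends to infinity. In both cases $\rho(w)\ne1$. ∎

This completes the proof of Theorem 1.

## 6. Proof of Theorem 2

(a) If $2j-1<q^{1-d}$, no $j$-generated subgroup of $F$ is heavy. So all $j$-generated subgroups of $G$ are free, whereas $G$ is not. If $j\le m$ and $2j-1\ge q^{1-d}$, then $\langle a_1,\dots,a_j\rangle$ is heavy. Its image contains $G^+$ and $a_1$, so it is $G$.

(b) A generating tuple lifts to a tuple generating a heavy subgroup. By Nielsen's theorem and Lemma 4(b), Nielsen moves make an initial part of this tuple conjugate to a fixed basis of a member of the finite list. A generating tuple of $G$ is Nielsen equivalent to its conjugates, so we can remove the conjugation. By Theorem 1(a), further moves turn each remaining entry into $1$ or $a_1$.

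(c) If $d<d_m$, Lemma 4(c) shows that $F$ is its own only heavy subgroup of rank at most $m$. By Theorem 1(b), an $m$-tuple generating a non-free subgroup lifts to a basis of $F$.

(d) Let $\mathcal L$ consist of the subwords of powers of cyclically reduced primitive words. We first show that its growth is less than $\omega_m$, using the last-fold argument of [HW].

Extend such a primitive word $p$ to a basis, and fold the corresponding wedge of loops onto the rose. If no fold is needed, $p$ is a letter. Otherwise, the graph $\Theta$ before the last fold has rank $m$ and two vertices. Both have degree at least 2, because the basis words are reduced and $p$ is cyclically reduced. All powers of $p$ are readable in $\Theta$.

Since $\Theta$ is not folded, some reduced two-edge path has an unreduced label. Deleting this transition strictly lowers the spectral radius of the irreducible non-backtracking matrix. By Lemma 4(c), the reduced words readable in $\Theta$ have growth less than $\omega_m$. There are finitely many possible $\Theta$, which proves the claim.

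Choose $d_m'\in(d_m,1/2)$ so that $\mathcal L$ is thin for $d<d_m'$. Let $d_m\le d<d_m'$. By Lemma 4(c) and Theorem 1(a), the tuple $(a_1,\dots,a_{m-1},a_m^2)$ generates $G$. If it were Nielsen equivalent to the standard tuple, then
$$p=ga_m^2g^{-1}\quad\text{in }G$$
for some cyclically reduced primitive $p$ and some word $g$.

By Lemma 8(b) and a comparison of stable translation lengths, $|p|$ is polynomial. The $p$-periodic line through $1$ and the $a_m$-periodic line through $g$ have the same ends. Both are quasigeodesics with polynomial constants, so they are at polynomial Hausdorff distance. Multiplying $g$ on the right by a power of $a_m$, we may thus take $|g|$ polynomial.

The reduced form of $p^nga_m^{-2n}g^{-1}$ has $O(|g|+t)$ windows outside $\mathcal L$. For polynomial $n$, Lemma 8(a) bounds its area by $O((|g|+t)/\ell)$. Abelianizing in $F$ gives
$$n\,\|p^{\rm ab}-2a_m^{\rm ab}\|_1=O(|g|+t).$$
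A sufficiently large polynomial $n$ forces $p^{\rm ab}=2a_m^{\rm ab}$. This contradicts primitivity. ∎

## 7. Proof of Theorem 3

We define $\mathcal P_\ell$ by finitely many conditions that hold w.o.p.: those used for Theorem 1 with $k=m$, and those introduced below. Each concerns one presentation only. So $R$ and $R'$ need not be independent.

Let $\varphi:G'\to G$ be injective. Its image is $m$-generated and not free, so it has index at most 2. As $\chi(G')=\chi(G)\ne0$, the index is 1. Let $\rho:F\to G$ be the composite of $F\to G'$ with $\varphi$. It defines an action of $F$ on $X$.

### Step 1. Short words have images of length $O(\ell)$

Put $s=\lfloor d\ell/10\rfloor$. We show that, after conjugating $\varphi$,
$$|\rho(h)|=O(\ell)\quad\text{whenever }|h|\le s-2.\tag{4}$$
The use of blocks is inspired by [DGP].

For $s/2\le s'\le s$, write $\ell=s_0+ns'$ with $s'\le s_0<2s'$. Then $n=O(1)$. A *pattern* is a set of cyclically reduced words $gu_1\cdots u_n$, with $|g|=s_0$ and $|u_i|=s'$, defined by fixing $g$ and imposing conditions on the consecutive pairs $(u_i,u_{i+1})$.

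There are $\exp(O(q^{2s}))$ patterns. A pattern with at least $q^{\ell-3s}$ words misses $R'$ with probability at most $\exp(-Nq^{-3s}/2)$. So w.o.p. all patterns of this size meet $R'$. This includes any pattern in which each successive $u_i$ ranges over a fixed positive proportion of the reduced words of length $s'$.

Choose a vertex $x$ minimizing the mean of $\operatorname{dist}(x,ux)$ over reduced words $u$ of length $s$. Let the integer $\kappa$ be a large constant multiple of $\delta$. Call $u$ *slow* if $\operatorname{dist}(x,ux)\le10\kappa$. We claim that at least 1% of the words are slow. Suppose not.

Say that $u$ *points to* a vertex $z$ if $(z|ux)_x\ge\kappa$. Suppose a proportion $p>0$ of the words point to $z$. Let $y\in[x,z]$ be at distance $\kappa$ from $x$. For $u$ not slow, thin triangles give
$$\operatorname{dist}(y,uy)\le\operatorname{dist}(x,ux)+2\kappa-2(y|ux)_x-2(y|u^{-1}x)_x+O(\delta).$$
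For slow $u$ this holds with an additional $4\kappa$. If $u$ points to $z$, then $(y|ux)_x\ge\kappa-O(\delta)$. Averaging and using the minimality of $x$, we get
$$0\le2\kappa-4p\kappa+0.04\kappa+O(\delta).$$
Hence $p\le0.52$.

Take $s'=s$ and fix a reduced $g$. Choose $u_1,\dots,u_n$ successively, none slow, so that $u_1$ does not point to $g^{-1}x$ and $u_{i+1}$ does not point to $u_i^{-1}x$. To make $gu_1\cdots u_n$ cyclically reduced, we forbid at most one first letter and one last letter at each step. The proportion of words available is always at least $9/16-0.52-0.01-o(1)>0.03$.

So some choice gives a relator of $G'$, and $u_1\cdots u_nx=g^{-1}x$. By (H1), $u_1$ points to this vertex. This contradiction proves the claim.

Write each slow word as $cuc^{-1}$ with $u$ cyclically reduced. The proportion of words with $|c|\ge i$ is $O(q^{-i})$. We can therefore fix a bounded $c$, and the first and last letters of $u$, and retain a fixed positive proportion of the words $u$ of length $s'=s-2|c|$. Their products are reduced, and each moves $x'=c^{-1}x$ by at most $10\kappa$.

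By the pattern condition for this $s'$, every reduced $g$ of length $s_0$ avoiding one first letter and one last letter moves $x'$ by at most $10n\kappa=O(\ell)$. By Lemma 5, every even word of length at most $s$ moves $x'$ by $O(\ell)$.

Thus every word of length at most $s-2$ preserves the pair $\{x',a_1x'\}$ up to distance $O(\ell)$. It then moves a midpoint of this pair by $O(\ell)$. This proves (4).

### Step 2. The generators have images of bounded length

The subgroup $J=\langle a_1^2,\dots,a_m^2\rangle$ has growth $\sqrt q<q^{1-d}$. By Lemma 8(b), it embeds in $G'$. So $\rho|_J$ is injective with free image. By Theorem 1(a), all its lifts are light.

Let $z_i$ be a geodesic word for $\rho(a_i)$, and start from the lift $a_i^2\mapsto z_i^2$. Let $w$ range over the elements $a_i^2$ and $a_i^2a_j^2$, and put $n=\lfloor s/5\rfloor$. By (4), each $\rho(w^n)$ is represented by a word of length $O(\ell)$. These relations have polynomial length, so they hold in $G_S$ for a small $S$.

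Proposition 10 gives a lift $\psi$ of $\rho|_J$ such that each $\psi(w)^n$ is a product of $O(1)$ conjugates of words of total length $O(\ell)$. By Lemma 9, each $\psi(w)$ has bounded cyclic length.

In a tree, the distance between the axes of $g$ and $h$ is at most half the translation length of $gh$. By Helly's property, some vertex $c$ of the Cayley tree of $F$ is within bounded distance of the axes of all the $\psi(a_i^2)$. So the words $y_i=c^{-1}\psi(a_i^2)c$ have bounded length.

We have $(c^{-1}z_ic)^2=y_i$ in $G_S$. Apply Proposition 10 in rank one to this relation. Since $C_0|y_i|/\ell<1$, the element $\pi(c^{-1}z_ic)$ has a lift whose square is $y_i$ in $F$. That lift has length at most $|y_i|$.

Thus, after conjugation, $\varphi$ is induced by an endomorphism of $F$ from a finite list independent of $\ell$. From now on, $\psi$ denotes this endomorphism. It is injective, since by (R) each fixed nontrivial word survives in $G'$.

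### Step 3. The endomorphism is a relabelling up to conjugation

Suppose it is not. Then $\lambda=\lambda(\psi)>1$. For an automorphism this is (S). If $\psi$ is not onto, counting images of random words and using Lemma 4(c) gives $q\le\omega_m^\lambda$, so again $\lambda>1$.

Fix a small $\varepsilon>0$, and put $\theta=1/\lambda+\varepsilon$ and $n=\lceil(1/\lambda+\varepsilon/2)t\rceil$. The subwords of length $t$ of the words $\psi(v)$ with $|v|=n$ form a $\theta$-dictionary $\mathcal D$. Call a cyclically reduced word $r$ of length $\ell$ *typical* if $|\psi(r)|\le(\lambda+\varepsilon)\ell$ and at most $\varepsilon\ell$ windows of $\psi(r)$ lie outside $\mathcal D$.

The proportion of typical words tends to 1. To see this, note that $\psi$ is a quasi-isometric embedding of trees. The images of the prefixes of $r$ therefore follow the geodesic $\psi(r)$ in bounded steps, monotonically up to bounded error. So all but $O(t)$ windows of $\psi(r)$ can be assigned, boundedly many to one, to subwords $v$ of $r$ of length $n$, in such a way that the window lies in $\psi(v)$ whenever $|\psi(v)|\ge t+C$. By (S), the expected proportion of subwords failing this inequality tends to zero. Markov's inequality and (S) give the assertion.

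By (R), every $\psi(r')$ with $r'\in R'$ has area at most a constant $K_0$ in $G$. By Hoeffding's inequality, w.o.p. at most $N/(10K_0)$ members of $R'$ are atypical.

For each $r'\in R'$, choose a minimal diagram over $R$ for $\psi(r')$. Suppose $r'$ is typical. Let its diagram have $K$ faces, index set $S$, and $y$ exterior windows. Then $y\le\min(\ell K,(\lambda+\varepsilon)\ell)$. At most half the matched windows are preferred, so
$$W\le\tfrac12(\ell K-y)+\theta y+\varepsilon\ell+O(t).$$
All terms in the sum in (2) are nonnegative, and the first is $\operatorname{ex}(S)$. Since $d+\varepsilon<1/2$, it follows that
$$\operatorname{ex}(S)\le(d+\theta+\varepsilon-1)y+2\varepsilon\ell\le\bigl(\max\{0,1-\lambda(1-d)\}+O(\varepsilon)\bigr)\ell.$$

As $\lambda>1$, we can choose $\varepsilon$ so that this is at most $x\ell$ with $x<d$. By Lemma 6, w.o.p. there are fewer than $q^{x\ell}$ such sets $S$. The set $S^*$ of all indices used in the diagrams, typical or not, therefore satisfies
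$$|S^*|\le K_0q^{x\ell}+N/10<N-m.$$

The isomorphism $\varphi$ factors through $G_{S^*}$. So $H_2(G;\mathbb Q)$ is a quotient of $H_2(G_{S^*};\mathbb Q)$, which has dimension at most $|S^*|$. This contradicts (R). Imposing these conditions for each of the finitely many possible $\psi$ proves (a).

### Step 4. No nontrivial relabelling preserves the relations

For (b), it suffices to show that w.o.p. $\sigma(r_1)\ne1$ in $G$ for each relabelling $\sigma\ne\mathrm{id}$. Otherwise $\sigma(r_1)$ has a minimal diagram with $O(1)$ faces.

Condition on $r_1$. Apply Lemma 6 to the other relators, with $\theta=1/2$, $\varepsilon<1/2-d$, and the dictionary of windows of $r_1^{\pm1}$ and $\sigma(r_1)^{\pm1}$. Consider the $K$ faces of index other than 1. Each of their regular windows is in the dictionary or is matched with another of their windows. So $W\le\ell K/2+O(t)$, and (2) forces $K=0$.

The diagram has $O(1)$ segments. Hence a subword of $\sigma(r_1)$ of length at least $c\ell$ occurs in $r_1^{\pm1}$ or in $\sigma(r_1)^{-1}$. This gives an isometry between two intervals of $r_1$ under which letters correspond by a fixed permutation.

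If the isometry is not the identity, at least $(c\ell-1)/2$ letters are determined by earlier letters. If it is the identity, the interval uses only letters fixed by $\sigma$. Both events have exponentially small probability, and there are polynomially many choices of intervals. This proves (b).

### Step 5. The algorithm

By (a), $G\cong G'$ exactly when, for some relabelling $\sigma$, the words $\sigma(R')$ are trivial in $G$ and the words $\sigma^{-1}(R)$ are trivial in $G'$.

By (R), a trivial word of length $\ell$ is a product of $O(1)$ conjugates of relators and their inverses, with conjugators of length $O(\ell)$. Checking all such products takes time $q^{O(\ell)}=N^{O(1)}$.

If $d<1/4$, then (R) allows only one face. So a trivial cyclically reduced word of length $\ell$ is a cyclic permutation of a relator or its inverse. This proves (c). ∎
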